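\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\Locus}{Locus}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\NE}{\overline{NE}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\subjclass[2020]{Primary 14N30; Secondary 14E30, 14J40, 14J45.}
\keywords{Adjunction theory, pseudoeffective threshold, Kodaira energy, nef value, rational curves}

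\begin{document}
\title[Polarized manifolds with large pseudoeffective threshold]{Polarized manifolds with pseudoeffective threshold\\ greater than half the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the polarized manifolds $(X,L)$ of dimension $n$ whose pseudoeffective threshold $\mu$ exceeds $n/2$. Either $K_X+\mu L$ defines a Fano fibration whose fibers are covered by lines, or $X$ is $\PP^n$ or its blow-up along a linear subspace. In particular, no threshold lies strictly between $n/2$ and $(n+1)/2$. For manifolds not covered by lines, we show that every threshold $\mu\ge 9(n+1)/20$ is computed by a family of conics.
\end{abstract}
\maketitle

\section{Introduction}

Sommese~\cite{So}, Fujita~\cite{Fu2} and Batyrev/Manin~\cite{BM} attached to a smooth complex projective variety $X$ with an ample line bundle $L$ the \emph{pseudoeffective threshold}
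\[
\mu(X,L)\ :=\ \min\{t\in\mathbb{R}\mid K_X+tL\text{ is pseudoeffective}\}.
\]
Up to normalization, it is also called the spectral value, the Kodaira energy or the Fujita invariant. It is bounded above by the \emph{nef value} $\tau(X,L)$, the least $t$ for which $K_X+tL$ is nef. A positive nef value is computed by a rational curve on $X$ itself. The threshold $\mu$ is harder to control: as $t$ decreases from $\tau$ to $\mu$, the class $K_X+tL$ may cross many Mori chambers, and the corresponding models are in general singular.

Put $n:=\dim X$. Classical adjunction theory describes the pairs for which $\mu$ is close to~$n$, see~\cite{Fu1,BS}. In particular, Fujita~\cite{Fu2} treats the range $\mu>n-3$. Beltrametti/Sommese~\cite[Conjecture~7.1.8]{BS} predicted that $\mu=\tau$ as soon as $\mu>(n+1)/2$. For toric results in this direction we refer to Dickenstein/Nill~\cite{DN} and Di~Rocco/Haase/Nill/Paffenholz~\cite{DHNP}, and for a recent account to~\cite[Section~1.1]{HK}. At $\mu=(n+1)/2$ the equality $\mu=\tau$ can fail. This raises two questions:
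\begin{itemize}[leftmargin=*]
\item Which values does $\mu$ take below $(n+1)/2$?
\item For which pairs $(X,L)$ near this bound does $\mu$ differ from $\tau$?
\end{itemize}

We answer both questions completely for $\mu>n/2$. A \emph{line}, respectively a \emph{conic}, is an irreducible rational curve of $L$-degree one, respectively two.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth complex projective variety of dimension $n\ge4$, let $L$ be an ample line bundle on $X$, and assume $\mu:=\mu(X,L)>n/2$. Then one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The divisor $K_X+\mu L$ is nef, and $X$ is covered by lines $\ell$ with $-K_X\cdot\ell=\mu$.
\item We have $(X,L)\cong(\PP^n,\OO(2))$.
\item The variety $X$ is the blow-up $\sigma\colon X\to\PP^n$ along a linear subspace of dimension $0\le k<(n-3)/2$, and $L=\sigma^*\OO(2)-E$, where $E$ is the exceptional divisor.
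\end{enumerate}
The invariants in the three cases are as follows:
\[
\begin{array}{c|ccc}
 & \textup{(i)} & \textup{(ii)} & \textup{(iii)}\\\hline
\mu & \text{an integer} & (n+1)/2 & (n+1)/2\\
\tau & \mu & (n+1)/2 & n-k-1
\end{array}
\]
\end{theorem}

Thus the interval $\bigl(n/2,(n+1)/2\bigr)$ is a gap in the set of thresholds. The list is no longer complete at $\mu=n/2$, and the value $n/2-1/6$ occurs in every odd dimension $n\ge5$. The examples with this value are covered by lines. Without a covering family of lines, half-integrality persists on an interval below $n/2$ whose length grows linearly with~$n$.

\begin{theorem}\label{thm:conics}
Let $X$ be a smooth complex projective variety of dimension $n$, let $L$ be an ample line bundle on $X$, and assume $\mu:=\mu(X,L)\ge 9(n+1)/20$. If $X$ is not covered by lines, then it is covered by conics $C$ with $-K_X\cdot C=2\mu$. In particular, $2\mu$ is an integer.
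\end{theorem}

The proofs have two main ingredients. The first is the optimal form of bend-and-break due to Jovanovic/Lehmann/Riedl~\cite{JLR}, which we apply to the nef divisor $K_X+\tau L$. It gives the range $\mu>(n+1)/2$ quickly, see Remark~\ref{rem:BS}. Most of our work concerns smaller values of~$\mu$. There we need the second ingredient: every subvariety of codimension less than $\mu/2$ contains a curve on which $K_X+\mu L$ is nonpositive. We prove this by following the subvariety through a minimal model program until it first meets an exceptional locus, a technique used by Casagrande~\cite{Ca} for divisors in Fano manifolds. Our comparison of covering families with fibers of extremal contractions follows Beltrametti/Sommese/Wi\'sniewski~\cite{BSW} and Andreatta/Occhetta~\cite{AO2}.

Section~\ref{sec:setting} fixes the notation and lists the known results that we use. Section~\ref{sec:codim} proves the statement on subvarieties of small codimension. In Section~\ref{sec:families}, we construct covering families of small degree and deduce Theorem~\ref{thm:conics}. Section~\ref{sec:examples} computes three examples. The proof of Theorem~\ref{thm:main} occupies Section~\ref{sec:classification}.

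\section{Rational curves and extremal rays}\label{sec:setting}

This section collects material from~\cite{Ko,KM} and several later sources. Throughout, $X$ is a smooth complex projective variety of dimension $n$ with canonical divisor $K:=K_X$, and $L$ is an ample line bundle. We write $\mu$ and $\tau$ for the two thresholds of $(X,L)$ and assume $\mu>0$. Curves are irreducible and complete, and $\equiv$ denotes numerical equivalence. Projective bundles parametrize quotients of rank one.

A \emph{family} of rational curves is an irreducible component $V$ of the normalized space $\operatorname{RatCurves}^n(X)$ of~\cite[II.2]{Ko}. We also write $V$ for the numerical class of its members. The family is \emph{unsplit} if it is proper, and \emph{covering} if its members sweep out a dense subset. Families of lines are unsplit, and an unsplit covering family has a member through every point. A covering family satisfies $-K\cdot V\ge2$ and is nonnegative on pseudoeffective divisors. In particular,
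\begin{equation}\label{eq:covering}
(K+\mu L)\cdot V\ \ge\ 0\qquad\text{for every covering family }V.
\end{equation}
We denote by $V_x$ the subfamily of members through a point $x$, and by $\Locus(V_x)$ their union. For a subvariety $Y\subseteq X$, the union of the members meeting $Y$ is $\Locus(V)_Y$.

\begin{proposition}[{\cite[IV.2.6, II.4.19]{Ko}, \cite[Lemmas~5.1 and~5.4]{ACO}}]\label{prop:loci}
Let $V$ be a family of rational curves on $X$.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*]
\item If $V_x$ is nonempty and proper, then $\Locus(V_x)$ is closed of dimension at least $-K\cdot V-1$, and every curve in it is numerically proportional to $V$. In particular, $-K\cdot V\le n+1$, and equality implies that $X$ has Picard number one.
\item Let $V$ be unsplit and covering, and let $Y\subseteq X$ be an irreducible closed subvariety. Then $\Locus(V)_Y$ is closed, and every curve in it is numerically equivalent to $\lambda C_Y+\lambda'V$ with a curve $C_Y\subseteq Y$, where $\lambda,\lambda'\in\QQ$ and $\lambda\ge0$. If $V$ is not in the linear span of the classes of curves in $Y$, then
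\[
\dim\Locus(V)_Y\ \ge\ \dim Y-K\cdot V-1 .
\]
\end{enumerate}
\end{proposition}

The \emph{length} $l(R)$ of a $K$-negative extremal ray $R$ is the least anticanonical degree of a rational curve with class in $R$.

\begin{proposition}[{\cite[Theorem~1.1]{Wi}, \cite[Theorem~5.1]{AO1}}]\label{prop:rays}
Let $\varphi$ be the contraction of a $K$-negative extremal ray $R$ of $X$, and let $F$ be an irreducible component of a nontrivial fiber.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*]
\item We have $\dim\Exc(\varphi)+\dim F\ge n+l(R)-1$. Hence $\dim F\ge l(R)-1$, and $\dim F\ge l(R)$ if $\varphi$ is birational.
\item If $\varphi$ is birational and all nontrivial fibers have dimension $l(R)$, then $\varphi$ is the blow-up of a smooth projective variety along a smooth irreducible subvariety of codimension $l(R)+1$.
\end{enumerate}
\end{proposition}

The next result replaces the constant $2n$ in the theorem of Miyaoka and Mori by~$n+1$.

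\begin{theorem}[{\cite[Theorem~1.1]{JLR}}]\label{thm:BB}
Let $H$ be a nef $\QQ$-divisor on $X$, and let $C\subseteq X$ be a curve with $K\cdot C<0$. Then every point of $C$ lies on a rational curve $\Gamma$ with
\[
H\cdot\Gamma\ \le\ (n+1)\,\frac{H\cdot C}{-K\cdot C}.
\]
\end{theorem}

We use three recognition results.

\begin{theorem}\label{thm:recognition}
Let $M$ be a smooth complex projective variety of dimension $m$.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*]
\item \textup{\cite[Corollary~0.4]{CMSB}} If $M$ is uniruled and $-K_M\cdot C\ge m+1$ for all rational curves $C$ through a general point, then $M\cong\PP^m$.
\item \textup{\cite{DH}} If $M$ is Fano and $-K_M\cdot C\ge m$ for all rational curves $C$, then $M$ is a projective space or a smooth quadric.
\item \textup{\cite[Lemma~2.12]{Fu1}} Let $\pi\colon M\to Y$ be a surjection onto a normal variety with all fibers of dimension $d$, and let $N$ be an ample line bundle on $M$. If $(G,N|_G)\cong(\PP^d,\OO(1))$ for a general fiber $G$, then $Y$ is smooth, $\pi_*N$ is locally free, and $M=\PP(\pi_*N)$ with tautological bundle $N$.
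\end{enumerate}
\end{theorem}

Finally, we recall the models that lie between the two thresholds.

\begin{construction}[Minimal model program with scaling]\label{con:mmp}
Since $K$ is not pseudoeffective, \cite[Corollaries~1.3.3 and~1.4.2]{BCHM} provide a sequence of divisorial contractions and flips
\[
X=X_0\dashrightarrow X_1\dashrightarrow\dots\dashrightarrow X_N
\]
of $\QQ$-factorial terminal projective varieties, and numbers $\tau=t_0\ge t_1\ge\dots\ge t_N=\mu$, with the following properties. Let $L_i$ be the push-forward of $L$ to $X_i$. Then $K_{X_i}+t_iL_i$ is nef and vanishes on a $K_{X_i}$-negative extremal ray, with contraction $\varphi_i$. For $i<N$, the map $X_i\dashrightarrow X_{i+1}$ is $\varphi_i$ or its flip. The last contraction $\varphi_N$ is a Mori fiber space, and we put $\Exc(\varphi_N):=X_N$.

By~\cite[Theorem~1]{Ka}, every irreducible component $B$ of $\Exc(\varphi_i)$ is covered by $\varphi_i$-contracted rational curves $\Gamma$ satisfying
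\begin{equation}\label{eq:kawamata}
-K_{X_i}\cdot\Gamma\ \le\ 2\bigl(\dim B-\dim\varphi_i(B)\bigr).
\end{equation}
As $-K_{X_i}$ is $\varphi_i$-ample, specialization yields such a curve through every point of $B$.
\end{construction}

\section{Subvarieties of small codimension}\label{sec:codim}

The divisors $L_i$ in Construction~\ref{con:mmp} need not be Cartier. A contracted curve may therefore have very small $L_i$-degree, and a large value of $t_i$ does not by itself force large fibers. This cannot happen for curves that meet the part of $X$ which has not yet been modified. The resulting statement holds for every positive~$\mu$.

\begin{proposition}\label{prop:codim}
Every irreducible closed subvariety $D\subseteq X$ of codimension less than $\mu/2$ contains a curve $C$ with $(K+\mu L)\cdot C\le0$.
\end{proposition}

\begin{proof}
We use Construction~\ref{con:mmp}. Define open sets $U_i$, each contained in both $X$ and $X_i$, by
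\[
U_0:=X,\qquad U_{i+1}:=U_i\setminus\Exc(\varphi_i).
\]
Since $\Exc(\varphi_N)=X_N$, there is an index $j$ such that $D\subseteq U_j$ and $D$ meets $\Exc(\varphi_j)$.

We first show that $L_j\cdot\Gamma\ge1$ for every curve $\Gamma\subseteq X_j$ meeting $U_j$. Choose a common resolution $p\colon W\to X$, $q\colon W\to X_j$ which is an isomorphism over $U_j$. The $\QQ$-divisor $q^*L_j-p^*L$ is $q$-exceptional, and its negative is $q$-nef. By the negativity lemma~\cite[Lemma~3.39]{KM} it is effective. Its support is disjoint from $U_j$, so it does not contain the strict transform $\widetilde\Gamma\subseteq W$. Moreover, $p$ does not contract $\widetilde\Gamma$. Thus
\[
L_j\cdot\Gamma\ =\ q^*L_j\cdot\widetilde\Gamma\ \ge\ p^*L\cdot\widetilde\Gamma\ \ge\ 1 .
\]

Now choose a component $B$ of $\Exc(\varphi_j)$ and a point $y\in B\cap D$. Let $\Gamma$ be a contracted curve through $y$ satisfying~\eqref{eq:kawamata}. Then
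\[
2\bigl(\dim B-\dim\varphi_j(B)\bigr)\ \ge\ -K_{X_j}\cdot\Gamma\ =\ t_j\,L_j\cdot\Gamma\ \ge\ \mu .
\]
Hence the fiber $F$ of $\varphi_j$ through $y$ has dimension at least $\mu/2$ at $y$. The variety $X_j$ is smooth at $y\in U_j$, so $\dim(D\cap F)\ge\dim D+\mu/2-n>0$. Take a curve $C\subseteq D\cap F$. It lies in $U_j$, and therefore
\[
(K+\mu L)\cdot C\ \le\ (K+t_jL)\cdot C\ =\ (K_{X_j}+t_jL_j)\cdot C\ =\ 0 .\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:compute}
Let $V$ be a covering family such that $V_x$ is nonempty and proper for some point $x$. If $-K\cdot V>n+1-\mu/2$, then $(K+\mu L)\cdot V=0$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:loci}(1), some component of $\Locus(V_x)$ has codimension less than $\mu/2$, and all its curves are numerically positive multiples of $V$. Proposition~\ref{prop:codim} gives $(K+\mu L)\cdot V\le0$. The opposite inequality is~\eqref{eq:covering}.
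\end{proof}

\section{Covering families of small degree}\label{sec:families}

We now produce a family to which Corollary~\ref{cor:compute} can be applied. Bend-and-break with respect to $L$ would only bound its degree from above. Using $K+\tau L$ instead, we also obtain a lower bound on its anticanonical degree.

\begin{proposition}\label{prop:family}
There are a covering family $V$ and a point $x$ such that $V_x$ is nonempty and proper, and
\begin{equation}\label{eq:family}
(K+\tau L)\cdot V\ \le\ (n+1)\Bigl(\frac{\tau}{\mu}-1\Bigr),
\qquad\qquad
L\cdot V\ \le\ \frac{n+1}{\mu}.
\end{equation}
\end{proposition}

\begin{proof}
By the rationality theorem, $H:=K+\tau L$ is a nef $\QQ$-divisor. Let $0<t<\mu$. Then $K+tL$ is not pseudoeffective, so by~\cite[Theorem~2.2]{BDPP} a general point of $X$ lies on a curve $C$ with $-K\cdot C>t\,L\cdot C$. By Theorem~\ref{thm:BB}, this point also lies on a rational curve $\Gamma$ with
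\[
H\cdot\Gamma\ \le\ (n+1)\Bigl(\frac{\tau\,L\cdot C}{-K\cdot C}-1\Bigr)\ <\ (n+1)\Bigl(\frac{\tau}{t}-1\Bigr).
\]
The $H$-degrees of curves form a discrete set. If $t$ is close enough to $\mu$, we therefore get
\begin{equation}\label{eq:bound}
H\cdot\Gamma\ \le\ (n+1)\Bigl(\frac{\tau}{\mu}-1\Bigr).
\end{equation}

Let $x$ be a very general point, so that every family with a member through $x$ is covering. Among the rational curves through $x$ satisfying~\eqref{eq:bound}, choose one of least $L$-degree, and let $V$ be a family containing it. If $V_x$ were not proper, its members would degenerate to a reducible or nonreduced cycle with rational components. A component through $x$ would have smaller $L$-degree. It would still satisfy~\eqref{eq:bound}, because $H$ is nef. Hence $V_x$ is proper.

Proposition~\ref{prop:loci}(1) now gives $-K\cdot V\le n+1$. Adding this inequality to~\eqref{eq:bound}, we find $\tau\,L\cdot V\le(n+1)\tau/\mu$.
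\end{proof}

\begin{lemma}\label{lem:ray}
Assume $\tau>\mu$. Then $K+\tau L$ is nef and big, and it vanishes on a $K$-negative extremal ray $R$ with birational contraction. We have $\tau\le l(R)\le n-1$. If moreover $\tau>n/2$, then $R$ is spanned by a line and $\tau=l(R)$.
\end{lemma}

\begin{proof}
The divisor $K+\tau L$ is nef and not ample, and it is big because $\tau>\mu$. The cone theorem provides $R$. A big divisor is positive on curves through a general point, so the contraction of $R$ is birational. By Proposition~\ref{prop:rays}(1) we have $l(R)\le n-1$. A rational curve $r$ computing the length satisfies $l(R)=\tau\,L\cdot r$, which gives the remaining claims.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conics}]
Let $V$ be as in Proposition~\ref{prop:family}. Then $L\cdot V\le(n+1)/\mu\le20/9$. Since $X$ is not covered by lines, $L\cdot V=2$. If $\tau=\mu$, then $(K+\mu L)\cdot V=0$ by~\eqref{eq:covering} and~\eqref{eq:family}. If $\tau>\mu$, then $\tau\le n-1$ by Lemma~\ref{lem:ray}, and~\eqref{eq:family} yields
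\[
n+1+K\cdot V\ \le\ \tau\Bigl(\frac{n+1}{\mu}-2\Bigr)\ \le\ \frac{2(n-1)}{9}\ <\ \frac{9(n+1)}{40}\ \le\ \frac{\mu}{2}.
\]
In this case $(K+\mu L)\cdot V=0$ follows from Corollary~\ref{cor:compute}.
\end{proof}

\section{Examples}\label{sec:examples}

The first example verifies the invariants in Theorem~\ref{thm:main}(iii). The other two show what happens at and just below $n/2$.

\begin{example}\label{ex:blowup}
Let $X$ be the blow-up of $\PP^n$ along a linear subspace $\Lambda$ of dimension $k<(n-3)/2$. Write $h$ for the pull-back of the hyperplane class and $E$ for the exceptional divisor. The nef cone is spanned by $h$ and $h-E$, and the pseudoeffective cone by $E$ and $h-E$. Hence $L:=2h-E$ is ample. From
\[
K+tL\ =\ (2t-n-1)\,h+(n-k-1-t)\,E
\]
we read off $\mu=(n+1)/2$ and $\tau=n-k-1$.

Any two points of $X$ are joined by a chain of lines. Indeed, projection from $\Lambda$ makes $X$ a $\PP^{k+1}$-bundle over $\PP^{n-k-1}$, and a fiber of $E\to\Lambda$ is a section of this bundle. The line bundle $L$ restricts to $\OO(1)$ on this section and on every fiber $\PP^{k+1}$.
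\end{example}

\begin{example}\label{ex:quadric}
Let $X$ be the blow-up of a smooth quadric of dimension $n\ge4$ at a point. With the same notation, $L:=2h-E$ is ample and
\[
K+tL\ =\ (2t-n)\,h+(n-1-t)\,E .
\]
Thus $\mu=n/2$ and $\tau=n-1$. This pair is not among those listed in Theorem~\ref{thm:main}, so the hypothesis there cannot be weakened to $\mu\ge n/2$.
\end{example}

\begin{example}\label{ex:thirds}
For $m\ge2$, let $X:=\PP\bigl(\OO(2)\oplus\OO^{\oplus(m-1)}\bigr)$ over $\PP^{m+2}$. Its dimension is $n=2m+1$. Let $\xi$ be the tautological class and $h$ the pull-back of the hyperplane class. The nef cone is spanned by $h$ and $\xi$, and the pseudoeffective cone by $h$ and $\xi-2h$. We have $-K=m\xi+(m+1)h$. For the ample class $L:=\xi+h$ this gives
\[
K+tL\ =\ (t-m)(\xi-2h)+(3t-3m-1)\,h .
\]
Hence $\mu=m+1/3=n/2-1/6$. For large $n$, this shows that the assumption on lines in Theorem~\ref{thm:conics} is needed.
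\end{example}

\section{The classification for $\mu>n/2$}\label{sec:classification}

In this section, we prove Theorem~\ref{thm:main}. From now on, $n\ge4$ and $\mu>n/2$. We fix a family $V$ as in Proposition~\ref{prop:family}. Since $(n+1)/\mu<3$, it consists of lines or of conics. We begin with the case in which the two thresholds agree.

\begin{lemma}\label{lem:nef}
If $\tau=\mu$, then $(X,L)$ is of type \textup{(i)} or \textup{(ii)}.
\end{lemma}

\begin{proof}
By~\eqref{eq:covering} and~\eqref{eq:family} we have $(K+\mu L)\cdot V=0$. If $V$ consists of lines, we are in case (i). Otherwise $-K\cdot V=2\mu>n$. By Proposition~\ref{prop:loci}(1), we get $2\mu=n+1$, and $X$ has Picard number one. Thus $K+\mu L\equiv0$. If $X$ is covered by lines, we are again in case (i). If not, every rational curve through a general point has anticanonical degree at least $2\mu=n+1$. Then $X\cong\PP^n$ by Theorem~\ref{thm:recognition}(1), and $L\cong\OO(2)$.
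\end{proof}

In the next three lemmas we assume $\tau>\mu$. Let $R$ be a ray as in Lemma~\ref{lem:ray}, let $r$ be a line spanning it, and let $\varphi\colon X\to X'$ be its contraction. Then $\tau=l(R)$ is an integer with $n/2<\tau\le n-1$. In particular, $\tau\ge3$. We put $p:=-K\cdot V$.

\begin{lemma}\label{lem:lines}
The family $V$ consists of lines, and $p\ge n-\tau$. Every irreducible component $F$ of a nontrivial fiber of $\varphi$ satisfies
\begin{equation}\label{eq:fiber}
\tau\ \le\ \dim F\ \le\ n+1-p\ \le\ \tau+1 .
\end{equation}
\end{lemma}

\begin{proof}
From~\eqref{eq:family}, $\mu>n/2$ and $\tau<n$ we obtain
\[
(K+\tau L)\cdot V\ <\ \frac{(n+1)(2\tau-n)}{n}\ <\ 2\tau-n+1 .
\]
The left hand side is an integer, so $\tau\,L\cdot V-p\le2\tau-n$.

Suppose $L\cdot V=2$. Then $p\ge n$. As $\mu>2$, Corollary~\ref{cor:compute} applies and gives $p=2\mu>n$. By Proposition~\ref{prop:loci}(1), the Picard number of $X$ is one. This is impossible, since $\varphi$ is birational. Hence $L\cdot V=1$ and $p\ge n-\tau$.

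The first inequality in~\eqref{eq:fiber} is Proposition~\ref{prop:rays}(1). The family $V$ is unsplit and covering, so its class does not lie on $R$. Proposition~\ref{prop:loci}(2) therefore gives $n\ge\dim F+p-1$.
\end{proof}

We next exclude the larger of the two possible fiber dimensions. It occurs in Example~\ref{ex:thirds}, so the bound $\mu>n/2$ has to be used once more. The argument leads to nef vector bundles with small first Chern class, as studied in~\cite{PSW}; we prove directly what we need about them.

\begin{lemma}\label{lem:blowup}
The variety $X'$ is smooth, and $\varphi$ is the blow-up of a smooth irreducible subvariety $Z\subseteq X'$ of codimension $\tau+1$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:rays}(2) and~\eqref{eq:fiber}, it suffices to rule out a fiber component $F$ of dimension $\tau+1$. Suppose that there is one. Then $p=n-\tau<\tau$, and $\Locus(V)_F=X$ by Proposition~\ref{prop:loci}(2).

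\emph{Step 1: $X$ is a projective bundle.} By Proposition~\ref{prop:loci}(2), every curve on $X$ is numerically equivalent to $\lambda r+\lambda'V$ with $\lambda\ge0$. The nef and big class
\[
\xi\ :=\ \frac{1}{\tau-p}\,(K+\tau L)
\]
satisfies $\xi\cdot r=0$ and $\xi\cdot V=1$. Hence also $\lambda'\ge0$, and $\NE(X)$ is spanned by $r$ and $V$. Let $\pi\colon X\to Y$ be the contraction of the ray spanned by $V$. Its restriction to $F$ is finite. It is surjective because $\Locus(V)_F=X$. Thus $\dim Y=\tau+1$, and a general fiber $G$ of $\pi$ has dimension $p-1$.

Any fiber of $\pi$ is the union of the sets $\Locus(V_y)$, where $y$ runs through its finitely many points on $F$. So each of its components meets $F$ in a nonempty finite set. Since $X$ is smooth, each component has dimension at most $n-\dim F=p-1$. Moreover, $-K_G\equiv pL|_G$, so $(G,L|_G)\cong(\PP^{p-1},\OO(1))$ by~\cite{KO}. By Theorem~\ref{thm:recognition}(3), the variety $Y$ is smooth and $X=\PP(\EE)$, where $\EE:=\pi_*L$ has rank $p$.

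\emph{Step 2: $Y$ is a projective space or a quadric.} The Picard number of $Y$ is one, and $L-\xi\equiv\pi^*A$ for a $\QQ$-divisor $A$ on $Y$. We have $\pi^*A\cdot r=1$, so $A$ is ample. Define $c\in\QQ$ by $\det\EE\equiv(p+c)A$. Intersecting with $r$ shows that $c$ is an integer. The restriction of $\xi$ to the preimage of a general complete intersection curve in $Y$ is nef and big. Therefore
\[
c\,A^{\tau+1}\ =\ \xi^p\cdot(\pi^*A)^{\tau}\ >\ 0,
\]
and $c\ge1$. Comparing degrees on $r$ and $V$, we find
\begin{equation}\label{eq:canonical}
-K\ \equiv\ p\,\xi+\tau\,\pi^*A .
\end{equation}
Together with $-K=pL-\pi^*(K_Y+\det\EE)$, this gives $-K_Y\equiv(\tau+c)A$.

Let $\nu\colon\PP^1\to Y$ be the normalization of a rational curve $C\subseteq Y$. Write $\nu^*\EE=\bigoplus\OO(d_i)$ with $d_1\le\dots\le d_p$. The pull-back of $\xi$ to $\PP(\nu^*\EE)$ is nef. It is not ample, since the preimage of $F$ contains a curve. Hence $A\cdot C=d_1$, so $A\cdot C$ is a positive integer. It follows that
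\[
-K_Y\cdot C\ =\ (\tau+c)\,A\cdot C\ \ge\ \tau+1\ =\ \dim Y .
\]
By Theorem~\ref{thm:recognition}(2), $Y$ is a projective space or a quadric. Taking for $C$ a straight line in $Y$, we get $A\equiv\OO_Y(1)$. Moreover, $c=2$ for the projective space and $c=1$ for the quadric.

\emph{Step 3: $\xi$ has too few sections.} We may now take $\xi$ to be the tautological line bundle of the nef vector bundle $\FF:=\EE(-1)$. By~\eqref{eq:canonical} and $p+\tau=n$,
\[
K+\frac n2\,L\ \equiv\ \Bigl(\tau-\frac n2\Bigr)\bigl(\xi-\pi^*A\bigr).
\]
This class is not pseudoeffective. Hence $H^0(Y,\FF(-j))=0$ for all $j\ge1$. For $j\le\tau$, the class
\[
(\xi-j\,\pi^*A)-K\ \equiv\ (p+1)\,\xi+(\tau-j)\,\pi^*A
\]
is nef and big. By Kawamata--Viehweg vanishing, $\FF(-j)$ has no higher cohomology. So all cohomology groups of $\FF(-j)$ vanish for $1\le j\le\tau$.

Through any point of $Y$ there is a smooth rational curve $C$ cut out by $\tau$ hyperplanes: a straight line if $Y$ is a projective space, and a plane conic if $Y$ is a quadric. In both cases, $\FF|_C$ is nef of rank $p$ and degree $2$. It is thus globally generated, with $h^0(C,\FF|_C)=p+2$. The Koszul resolution of $\OO_C$ shows that restriction $H^0(Y,\FF)\to H^0(C,\FF|_C)$ is an isomorphism. Hence $\FF$ is globally generated, and $\xi$ defines a morphism $X\to\PP^{p+1}$. Since $n=p+\tau>p+1$, this contradicts the bigness of $\xi$.
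\end{proof}

Let $E$ be the exceptional divisor of $\varphi$, and put $K':=K_{X'}$. Then $K=\varphi^*K'+\tau E$. As $K+\tau L$ vanishes on $R$, we have $L=\varphi^*L'-E$ for a line bundle $L'$ on $X'$. Thus
\begin{equation}\label{eq:pullback}
K+tL\ =\ \varphi^*(K'+tL')+(\tau-t)\,E .
\end{equation}
In particular, $K'+\tau L'$ is nef. For $t\le\tau$, the divisor $K'+tL'$ is pseudoeffective if and only if $K+tL$ is.

\begin{lemma}\label{lem:reduction}
The pair $(X',L')$ has the following properties.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*]
\item Every curve $C\subseteq X'$ with $L'\cdot C=1$ that meets $Z$ is contained in $Z$.
\item There is no unsplit covering family $W$ on $X'$ with $L'\cdot W=1$ and $-K'\cdot W>n/2$.
\item The line bundle $L'$ is ample.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) failed, the strict transform of $C$ would have nonpositive $L$-degree. For (2), suppose that $W$ exists, and take $z\in Z$. Then $\Locus(W_z)\subseteq Z$ by (1). By Proposition~\ref{prop:loci}(1), this locus has dimension greater than $n/2-1$. But $\dim Z=n-\tau-1<n/2-1$.

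We turn to (3). Put $v:=\varphi_*V$. Since $E\cdot V\ge0$, we have
\[
L'\cdot v=1+E\cdot V>0,\qquad -K'\cdot v=p+\tau\,E\cdot V>0 .
\]
We claim that every curve in $Z$ is numerically proportional to $v$ on $X'$. Suppose that a curve $\Gamma\subseteq Z$ is not. Then $S:=\varphi^{-1}(\Gamma)$ is irreducible of dimension $\tau+1$, and $V$ is not in the span of the curves in $S$. By Proposition~\ref{prop:loci}(2) and $p\ge n-\tau$, we obtain $\Locus(V)_S=X$. So every curve on $X'$ is numerically equivalent to $\lambda\Gamma+\lambda'v$ with $\lambda\ge0$. Therefore $X'$ has Picard number two, and $v$ spans a $K'$-negative extremal ray. Let $\psi\colon X'\to B$ be its contraction. Since $\Locus(V)_S=X$, the base $B=\psi(\Gamma)$ is a curve. The line bundle $L'$ is $\psi$-ample.

Define $s>0$ by $(K'+sL')\cdot v=0$. A general fiber $G$ of $\psi$ is a Fano manifold of dimension $n-1$ with $-K_G\equiv sL'|_G$. By Mori's theorem it is covered by rational curves of anticanonical degree at most $n$. If $s>n/2$, these curves have $L'$-degree one. They then give a covering family on $X'$, which is unsplit because $L'$ is $\psi$-ample. This contradicts (2). Hence $s\le n/2$.

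So $K'+\frac n2L'$ is nonnegative on $v$. It is not pseudoeffective, hence not nef, and must be negative on the second extremal ray $R'$ of $X'$. As $K'+\tau L'$ is nef, $L'$ is positive on $R'$. It follows that $R'$ is $K'$-negative with $l(R')>n/2\ge2$. By Proposition~\ref{prop:rays}(1), the contraction of $R'$ has a fiber of dimension at least two. The morphism $\psi$ maps this fiber to the curve $B$, and so contracts a curve in it. The class of that curve lies on both extremal rays of $X'$. This contradiction proves the claim.

Now let $M$ be an ample divisor on $X'$. Choose a rational number $\varepsilon>0$ so small that $L-\varepsilon\varphi^*M$ is ample and $(L'-\varepsilon M)\cdot v>0$. By the claim, $L'-\varepsilon M$ is positive on all curves in $Z$. For a curve $C\not\subseteq Z$ with strict transform $\widetilde C$, we have
\[
(L'-\varepsilon M)\cdot C\ =\ (L-\varepsilon\varphi^*M)\cdot\widetilde C+E\cdot\widetilde C\ >\ 0 .
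\]
Hence $L'-\varepsilon M$ is nef, and $L'$ is ample.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on the Picard number of $X$. If $\tau=\mu$, which is always the case for Picard number one, Lemma~\ref{lem:nef} applies. Let $\tau>\mu$. By Lemmas~\ref{lem:blowup} and~\ref{lem:reduction}(3), the pair $(X',L')$ is a polarized manifold of smaller Picard number. By~\eqref{eq:pullback}, it has the same pseudoeffective threshold $\mu$. Hence it is of type (i), (ii) or (iii).

Type (i) is excluded by Lemma~\ref{lem:reduction}(2). In type (iii), any two points of $X'$ are joined by a chain of lines, by Example~\ref{ex:blowup}. Lemma~\ref{lem:reduction}(1) would then give $Z=X'$. Therefore $(X',L')\cong(\PP^n,\OO(2))$ and $\mu=(n+1)/2$.

A straight line through two distinct points of $Z$ is contained in $Z$, since otherwise its strict transform would have nonpositive $L$-degree. So $Z$ is a linear subspace. Its dimension $k=n-\tau-1$ is less than $(n-3)/2$, because $\tau>\mu$. Thus $(X,L)$ is of type (iii). The values of $\mu$ and $\tau$ are clear in cases (i) and (ii), and were computed in Example~\ref{ex:blowup} for case (iii).
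\end{proof}

As a consequence, we obtain the upper half of the spectrum of thresholds.

\begin{corollary}
Let $n\ge4$. The values greater than $n/2$ taken by $\mu(X,L)$ on polarized manifolds of dimension $n$ are exactly $(n+1)/2$ and the integers $m$ with $n/2<m\le n+1$.
\end{corollary}

\begin{proof}
No other value occurs, by Theorem~\ref{thm:main} and the bound $\mu\le n+1$ from~\eqref{eq:family}. The value $(n+1)/2$ is attained by $(\PP^n,\OO(2))$. The integer $m$ is attained by the product of $(\PP^{m-1},\OO(1))$ with a polarized abelian variety of dimension $n-m+1$.
\end{proof}

\begin{remark}\label{rem:BS}
For $\mu>(n+1)/2$, Theorem~\ref{thm:main} gives the equality $\mu=\tau$ predicted in~\cite[Conjecture~7.1.8]{BS}. This range needs neither Section~\ref{sec:codim} nor Lemmas~\ref{lem:blowup} and~\ref{lem:reduction}. Indeed, if $\tau>\mu>(n+1)/2$, then~\eqref{eq:family} shows directly that $V$ consists of lines with $p>n+1-\tau$. This contradicts the first two inequalities of~\eqref{eq:fiber}.
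\end{remark}

\begin{remark}
In case (i) of Theorem~\ref{thm:main}, the divisor $K+\mu L$ is nef and not big. By the base point free theorem, it defines a fibration whose general fiber $G$ is a Fano manifold with $-K_G=\mu L|_G$. The theorem does not classify these Fano manifolds of large index.
\end{remark}

\begin{remark}
We do not claim that the constant $9/20$ in Theorem~\ref{thm:conics} is optimal. It results from the factor $2$ in~\eqref{eq:kawamata} and the estimate $\tau\le n-1$.
\end{remark}

\end{document}
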